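\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\def\CC{\mathbb{C}}\def\PP{\mathbb{P}}\def\QQ{\mathbb{Q}}
\def\cO{\mathcal{O}}\def\cC{\mathcal{C}}\def\cI{\mathcal{I}}
\def\cP{\mathcal{P}}\def\cS{\mathcal{S}}\def\cU{\mathcal{U}}
\def\cZ{\mathcal{Z}}
\def\fsl{\mathfrak{sl}}
\def\lra{\longrightarrow}
\def\ev{\mathrm{ev}}

\begin{document}

\title{Prime Fano counterexamples to Conjecture $\cO$ and Gamma conjecture I}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Conjecture $\cO$ and Gamma conjecture I of Galkin, Golyshev and
Iritani both fail for Fano manifolds of Picard number one. The counterexamples
are Pasquier's horospherical varieties $X_m$, defined from the spin
representation of $Spin_{2m+1}$. We compute their small quantum cohomology rings.
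For $m\ge 500$ we deduce that $X_m$ violates Conjecture $\cO$ if $m$ is odd. If $m$
is even, it satisfies Conjecture $\cO$ and violates Gamma conjecture I.
\end{abstract}

\maketitle

\section{Introduction and Results}

\subsection*{The two conjectures}
Let $M$ be a complex Fano manifold of dimension $n$. We suppose that $M$ is prime,
meaning that its Picard number is one. We denote the ample generator by $H$ and
the index by $r$, so that $c_1(M)=rH$. The small quantum product $*$ depends on a
parameter $q$ of degree $r$ (degrees will always be complex degrees). Let $T=T(M)$
be the spectral radius of the operator $c_1(M)*$ on the even cohomology, at $q=1$.

{\it Conjecture $\cO$} of Galkin, Golyshev and Iritani \cite{ggi} states that $T$ is
a simple eigenvalue of this operator, and that any eigenvalue $u$ of modulus $T$
satisfies $u^r=T^r$.

The second conjecture concerns Givental's $J$-function
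$$J_M(\tau)=\tau^{c_1(M)}\Big(1+\sum_{d\ge 1}\tau^{rd}\,
\ev_*\frac{[\overline{M}_{0,1}(M,d)]^{vir}}{1-\psi}\Big).$$
Its component of degree zero is the {\it quantum period}
$$G_M(\tau)=\sum_{d\ge 0}G_d(M)\tau^{rd},\qquad G_0(M)=1,\quad
G_d(M)=\langle [pt]\psi^{rd-2}\rangle_d .$$
When $M$ satisfies Conjecture $\cO$, there is a nonzero cohomology class
$\alpha_M$, called the principal asymptotic class, such that
\begin{equation}\label{asymptotic}
J_M(\tau)=\tau^{-n/2}e^{T\tau}\big(\alpha_M+O(\tau^{-1})\big)
\qquad\text{as }\tau\to+\infty
\end{equation}
(see \cite[section 3]{ggi} and \cite[section 3]{gi}). {\it Gamma conjecture I}
states that $\alpha_M$ is proportional to
$\widehat\Gamma_M=\prod_i\Gamma(1+\gamma_i)$, where the $\gamma_i$ are the Chern
roots of $TM$.

\subsection*{Prime Fano manifolds}
Both conjectures were formulated for arbitrary Picard number, but much of the
evidence comes from prime Fano manifolds. They hold for Grassmannians \cite{ggi},
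for prime Fano threefolds \cite{gz}, and for Fano complete intersections in
projective space \cite{gi,ss,ke}. For rational homogeneous spaces, Conjecture $\cO$
is due to Cheong and Li \cite{cl}, and Gamma conjecture I to Chow \cite{chow}.
Conjecture $\cO$ is also known for odd symplectic Grassmannians \cite{lms}. It was
checked for three other horospherical varieties in \cite{bfss}, using the quantum
Chevalley formulas of \cite{gpps}.

On the other hand, Galkin, Hu, Iritani, Ke, Li and Su \cite{ghikls} found
counterexamples to both conjectures among the toric manifolds
$\PP_{\PP^n}(\cO\oplus\cO(n))$. These have Picard number two and contain a
contractible divisor with very negative normal bundle. A prime Fano manifold has
no such contraction, and its only K\"ahler parameter merely rescales the spectrum.
To our knowledge, both conjectures have remained open in the prime case. The
purpose of this paper is to disprove them.

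\subsection*{Spinor bundles and horospherical varieties}
Let $m\ge 2$, and let $V=\CC^{2m+1}$ be endowed with a non-degenerate quadratic form
$Q$. It acts on the spin representation $\Delta$, of dimension $2^m$, with
$v.v.\delta=Q(v)\delta$. We will use the two orthogonal Grassmannians
$$Y=OG(m-1,V),\qquad Z=OG(m,V),$$
and their tautological bundles $\cU_Y$ and $\cU_Z$.

The variety $Z$ is the variety of pure spinors in $\PP(\Delta)$. If $\delta$ is pure
with annihilator $U$, then $v.\delta\in\CC\delta$ exactly when $v\in U^\perp$. For
$[U]\in Y$, the spinors killed by $U$ form a plane $\cS_U$, whose nonzero elements
are all pure. This defines a rank two spinor bundle $\cS$ on $Y$, with
$\det\cS=\det\cU_Y=\cO_Y(-1)$, and an embedding of $Y$ in $G(2,\Delta)$. Clifford
multiplication identifies $U^\perp/U$ with $\fsl(\cS_U)$.

Denote by $\sigma:\Delta\oplus\CC\to\Delta$ the projection, and by $L_0$ its kernel.
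The variety we are interested in is
$$X=X_m=\big\{[P]\in G(2,\Delta\oplus\CC),\quad
\sigma(P)\subset\cS_U\text{ for some }[U]\in Y\big\}.$$
In the Pl\"ucker embedding, it is the closure of the $Spin(V)$-orbit of the sum of
two highest weight vectors, of weights $\omega_{m-1}$ and $\omega_m$. So it is the
horospherical variety $(B_m,\omega_{m-1},\omega_m)$, which is smooth by
\cite[Theorem 0.1]{pasquier}. This is also the series in which Kanemitsu found
unstable tangent bundles \cite{kanemitsu}.

The planes in $X$ that contain $L_0$ form a copy of $Z$, of codimension $m$. Each of
the other ones is the graph of a linear form on some $\cS_U$. So
$X^\circ=X\setminus Z$ is the total space of $\cS^\vee$ over $Y$. Since $Y$ has index
$m+1$, it follows that $X$ is a prime Fano manifold with
$$n=\frac{m(m+3)}{2},\qquad r=m+2,\qquad H=c_1(\cP^\vee),$$
where $\cP$ is the tautological rank two bundle.

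\begin{lemma}\label{free}
Let $f:\PP^1\to X$ be a morphism with $f(\infty)\in X^\circ$. Then $f^*TX$ is
globally generated. If $f$ has even degree $2a$, its general deformation with
$f(\infty)$ fixed pulls $\cP$ back to $\cO(-a)^{\oplus 2}$.
\end{lemma}

\proof The group $G=Spin(V)\ltimes Hom(\Delta,\CC)$ acts on $X$, transitively on
$X^\circ$. The stabilizer of $[U]\in Y$ in $Spin(V)$ maps onto $GL(\cS_U)$, so $G$ is
even transitive on the frame bundle of $\cP$ over $X^\circ$. In the Atiyah sequence
$$0\lra End(\cP)\lra At(\cP)\lra TX\lra 0,$$
the middle term is therefore generated over $X^\circ$ by global sections. So
$f^*At(\cP)$ has no negative summand, and the same holds for $f^*TX$. In particular
the deformations of $f$ fixing $f(\infty)$ are unobstructed. Moreover
$H^1(f^*At(\cP)(-1))=0$, so their Kodaira-Spencer map
$$H^0(f^*TX(-1))\lra H^1(End(f^*\cP)(-1))\lra H^1(End(f^*\cP))$$
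is surjective. They thus induce a versal deformation of $f^*\cP$, whose general
member is balanced. \qed

\subsection*{Results I: The counterexamples}
Our main results are the following two statements.

\medskip\noindent {\bf Theorem A.} {\it Let $m\ge 500$. The eigenvalues of maximal
modulus of $c_1(X_m)*$ are simple, and they are exactly the solutions of
$$u^{m+2}=(-1)^m\,T^{m+2}.$$
Therefore Conjecture $\cO$ fails for $X_m$ when $m$ is odd, and holds when $m$ is
even. Moreover $T(X_m)\sim m^3/\pi^2$ as $m\to\infty$.}

\medskip\noindent {\bf Theorem B.} {\it Let $m\ge 500$ be even. The degree zero
component of the principal asymptotic class of $X_m$ vanishes. Therefore Gamma
conjecture I fails for $X_m$.}

\medskip
The bound $500$ is chosen to keep the estimates short, and we have not tried to
optimize it. A similar dependence on parity occurs in the toric examples of
\cite{ghikls}. That paper also proposes modified forms of Gamma conjecture I, which
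we do not discuss.

\subsection*{Results II: The quantum cohomology ring}
Both theorems rely on a presentation of the quantum cohomology of $X_m$. Take
variables $e_1,\ldots,e_{m+1}$, with $e_i$ of degree $i$. Let $e_0=1$, and $e_i=0$
for the other values of $i$. Define
$$A(t)=\sum_i e_it^{m+1-i},\qquad R_i=\sum_j(-1)^je_je_{2i-j},\qquad
\eta=-R_1=e_1^2-2e_2 .$$
Finally, define two polynomials $\zeta$ and $\zeta'$, of degrees $m$ and $m+1$, by
$$A(t)\equiv \zeta t+\zeta' \pmod{t^2-\eta}.$$

\medskip\noindent {\bf Theorem C.} {\it For any $m\ge 2$ there is an isomorphism,
sending $H$ to $e_1$,
$$QH^*(X_m,\QQ)\simeq\QQ[q,e_1,\ldots,e_{m+1}]\big/
\big(R_2,\ldots,R_m,\;\;\zeta'+e_1\zeta,\;\;e_2\zeta-2q\big).$$}

The generators are the Chern classes of a maximal isotropic subbundle of
$V\oplus\fsl(\cP)$. Following the method of Siebert and Tian \cite{st}, we only need
the quantum corrections to the classical relations. Since these relations have
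degree less than $2r$, only lines contribute. The corrections have degree less than
the codimension of $Z$, so the lines contained in $Z$ can be ignored.

Theorem A then becomes an elementary question about the roots of a trinomial. For
Theorem B, which is proved in the last section, we compare the quantum period of
$X_m$ with that of the spinor variety of $Spin_{2m+4}$.

\section{Proofs}

For a vector bundle $E$ with Chern roots $x_i$, we let $c_t(E)=\prod_i(t+x_i)$.
Cohomology has rational coefficients unless otherwise stated. We endow
$V\oplus\fsl(\cP)$ with the non-degenerate quadratic form $Q(v)+\det\xi$. For
$[P]\in X$, let
$$\cI_P=\big\{(v,\xi)\in V\oplus\fsl(P),\quad
v.\sigma(p)=\sigma(\xi p)\text{ for all }p\in P\big\}.$$
We will also need the variety $X'$ of pairs $(L\subset P)$, where $[P]\in X$ and
$L\ne L_0$ is one-dimensional. It maps to $Z$ by $L\mapsto\sigma(L)$. Pull-backs are
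omitted from the notation.

\begin{prop}\label{bundle}
The spaces $\cI_P$ form a maximal isotropic subbundle $\cI$ of $V\oplus\fsl(\cP)$,
of rank $m+2$. There are exact sequences
\begin{align}
0\lra\cU_Y\lra\;&\cI\lra\fsl(\cP)\lra 0 &&\text{on }X^\circ,\label{onY}\\
0\lra Hom(\cP/L_0,L_0)\lra\;&\cI\lra\cU_Z^\perp\lra 0 &&\text{on }Z,\label{onZ}\\
0\lra\cU_Z^\perp\lra\;&\cI\lra Hom(L,\cP/L)\lra 0 &&\text{on }X'.\label{onL}
\end{align}
\end{prop}

\proof If $(v,\xi)\in\cI_P$, then $Q(v)\sigma(p)=\sigma(\xi^2p)=-\det(\xi)\sigma(p)$
for all $p\in P$. Since $\sigma(P)\ne 0$, the space $\cI_P$ is isotropic, hence of
dimension at most $m+2$.

Suppose that $\sigma$ maps $P$ isomorphically to $\cS_U$. Then $\cI_P$ contains the
graph of the surjection $U^\perp\to\fsl(\cS_U)$. This graph has dimension $m+2$, which
gives (\ref{onY}).

Suppose that $P=\CC\delta\oplus L_0$, where $\delta$ is pure with annihilator $U$.
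Then $(v,\xi)$ belongs to $\cI_P$ exactly when $\xi$ preserves $L_0$, and $v$
multiplies $\delta$ by the eigenvalue of $\xi$ on $P/L_0$. This gives (\ref{onZ}), and
the dimension is $m+2$ again. So $\cI$ is the kernel of a morphism of constant rank.

Finally let $(L\subset P)\in X'$, and let $U$ be the annihilator of $\sigma(L)$. The
kernel $K$ of the natural map $\cI_P\to Hom(L,P/L)$ consists of the pairs with
$\xi L\subset L$. For such a pair $v$ preserves $\sigma(L)$, so $v\in U^\perp$. If
$v=0$, the image of $\xi$ is contained in $L_0$. Then $\xi$ kills $L$, and being
traceless it must vanish. So $K$ injects into $U^\perp$, which has dimension $m+1$.
Comparing dimensions, we get (\ref{onL}). \qed

\medskip
A non-isotropic vector of $V$ never belongs to $\cI_P=\cI_P^\perp$. It thus defines a
nowhere vanishing section of $\cI^\vee$, and $c_{m+2}(\cI^\vee)=0$. From now on we let
$e_i=c_i(\cI^\vee)$, so that $c_t(\cI^\vee)=tA(t)$.

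\begin{prop}\label{classical}
The ring $H^*(X)$ has dimension $(m+2)2^{m-1}$ and is generated by the $e_i$. In
this ring $e_1=H$, $\zeta=[Z]$, and
$$R_2=\cdots=R_m=0,\qquad \zeta'+e_1\zeta=0,\qquad e_2\zeta=0.$$
\end{prop}

\proof Since $X^\circ$ retracts onto $Y$, and $Y$ and $Z$ have no odd cohomology, we
have exact sequences
\begin{equation}\label{gysin}
0\lra H^{2k-2m}(Z)\lra H^{2k}(X)\lra H^{2k}(X^\circ)=H^{2k}(Y)\lra 0,
\end{equation}
also with integer coefficients. So $H^*(X)$ has dimension $2^m+m2^{m-1}$, and
$e_1=H$ by (\ref{onY}).

The quotient of $V\oplus\fsl(\cP)$ by $\cI$ is $\cI^\vee$. By the Whitney formula,
$R_i=0$ for $i\ge 2$, and $\eta=c_1(\cP)^2-4c_2(\cP)$. In other words $e_2=2c_2(\cP)$.
The three sequences of Proposition \ref{bundle} now read
\begin{equation}\label{three}
A(t)_{|X^\circ}=(t^2-\eta)c_t(\cU_Y^\vee),\quad
A(t)_{|Z}=(t-H)c_t(\cU_Z^\vee),\quad
A(t)_{|X'}=(t+\ell)c_t(\cU_Z^\vee),
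\end{equation}
where $\ell=c_1(Hom(\cP/L,L))$. By the first identity, $\zeta$ and $\zeta'$ vanish on
$X^\circ$. Since $\zeta$ is an integral class, it is an integer multiple of $[Z]$.

To find this integer, fix a pure spinor $\delta$. The planes $P$ such that
$\CC\delta\subset P\subset V.\delta\oplus L_0$ form a linear space $\PP^m\subset X$,
which meets $Z$ at a single point. It lifts to $X'$ by taking $L=\CC\delta$. On this
linear space $\eta=H^2$, and
$$A(t)=t^m(t+H)\equiv H^m(t+H)\pmod{t^2-H^2}.$$
So $\zeta$ has degree one on $\PP^m$. Since $Z\cdot\PP^m$ is a positive integer, we
get $\zeta=[Z]$. As $\cP_{|Z}$ contains the trivial line bundle $L_0$, this implies
that $e_2\zeta=0$.

For the remaining relation we let $\CC^*$ act by rescaling $L_0$. The fixed locus in
$X$ is $Y\sqcup Z$. All our bundles and sequences are equivariant, so $\eta$, $\zeta$
and $\zeta'$ have natural equivariant lifts. We lift $H$ to
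$\tilde H=c_1(\cP^\vee)+2c_1(L_0)$, whose restriction to $Z$ is
$c_1(Hom(\cP/L_0,L_0))$. On $Y$, the lifts of $\zeta$ and $\zeta'$ vanish. On $Z$, we
have $\eta=\tilde H^2$, hence $\zeta\tilde H+\zeta'=A(\tilde H)=0$ by (\ref{onZ}). The
restriction to the fixed locus is injective in equivariant cohomology, so
$\zeta\tilde H+\zeta'=0$ on $X$.

Finally, $H^*(Y)$ is generated by $\eta$ and the Chern classes of $\cU_Y$, while
$H^*(Z)$ is generated by the Chern classes of $\cU_Z$. By (\ref{three}), the subring
generated by the $e_i$ maps onto both. It also contains $[Z]$, so it is the whole of
$H^*(X)$ by (\ref{gysin}) and the projection formula. \qed

\medskip
In degree at most $m+1$, the quantum product coincides with the classical one. In
particular the identities $\zeta=[Z]$ and $\zeta'+e_1\zeta=0$ remain true in quantum
cohomology. Here is what happens to the other relations.

\begin{prop}\label{quantum}
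In $QH^*(X)$ we have $\sum_j(-1)^je_j*e_{2i-j}=0$ for $2\le i\le m$, and
$e_2*[Z]=2q$.
\end{prop}

\proof These expressions have degree less than $2r$, so we only need their
coefficients of $q$.

Let $F$ be the variety of lines in $X$ that are not contained in $Z$. Let
$\pi:\cC\to F$ be the universal line, and $\ev:\cC\to X$ the evaluation. By Lemma
\ref{free} these lines are free. So $F$ is smooth of the expected dimension, and
$\ev$ is smooth. Moreover $\ev$ is proper over $X^\circ$. For $a\in H^*(X)$, let
$\hat a=\pi_*\ev^*a$. The part of $\overline{M}_{0,3}(X,1)$ that lies over $F$ is
unobstructed and maps birationally onto $\cC\times_F\cC\times_F\cC$. Therefore the
coefficient $(a*b)_1$ of $q$ in $a*b$ satisfies
\begin{equation}\label{lines}
(a*b)_{1}=\ev_*\pi^*(\hat a\,\hat b)\qquad\text{on }X^\circ .
\end{equation}

A line in $G(2,\Delta\oplus\CC)$ is a pencil of planes containing a fixed
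one-dimensional space $L$. For a line in $F$ we have $L\ne L_0$. So $\cC$ maps to
$X'$, and the pull-back of $\cU_Z$ comes from $F$. The class $\ell$ has degree one on
the fibers of $\pi$, and we deduce from (\ref{three}) that
$$\hat e_j=c_{j-1}(\cU_Z^\vee).$$
Since $c(\cU_Z)c(\cU_Z^\vee)=1$, we get $\sum_j(-1)^j\hat e_j\hat e_{2i-j}=0$ for
$i\ge 2$. By (\ref{lines}), the class $\sum_j(-1)^j(e_j*e_{2i-j})_1$ vanishes on
$X^\circ$. For $i\le m$ its degree $2i-m-2$ is smaller than $m$, so it vanishes on $X$
by (\ref{gysin}).

There remains to compute the number $(e_2*[Z])_1$, which is the degree of
$\hat e_2\hat\zeta$ on the fiber of $\ev$ over a point $[P]\in X^\circ$. The map $\ev$
is smooth, and a line of $F$ meets $Z$ at most once. So $\hat\zeta$ is the class of
the reduced subvariety of lines meeting $Z$. This subvariety is $G$-invariant and
$X^\circ$ is homogeneous, so its intersection with our fiber is reduced as well. A
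line through $[P]$ meets $Z$ exactly when it is a pencil of planes in $P\oplus L_0$.
Such lines are parametrized by the choice of $L\subset P$, that is, by a $\PP^1$
which maps isomorphically to a line of $Z\subset\PP(\Delta)$. On this line
$\hat e_2=c_1(\cU_Z^\vee)$ has degree two. \qed

\medskip
We call a {\it solution} any point $(q,e_1,\ldots,e_{m+1})\in\CC^{m+2}$ that
satisfies the relations of Theorem C. Given a solution, we write
$$A(t)=\prod_{i=0}^m(t+x_i),\qquad H=e_1=\sum_{i=0}^m x_i,\qquad \eta=y^2,\qquad
\kappa=R_{m+1}.$$
The relations $R_2=\cdots=R_m=0$ are equivalent to
\begin{equation}\label{trinomial}
\prod_{i=0}^m(t^2-x_i^2)=t^{2m}(t^2-y^2)+\kappa .
\end{equation}
The next relation gives $A(\pm y)=\zeta(\pm y-H)$. Since $H^2-y^2=2e_2$, the last one
then yields
\begin{equation}\label{bethe}
(H+y)A(y)=(H-y)A(-y)=-4q,
\end{equation}
\begin{equation}\label{kappa}
(-1)^{m+1}\kappa=A(y)A(-y)=4q\zeta .
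\end{equation}
Conversely, for $y\ne 0$ the equations (\ref{bethe}) are equivalent to the last two
relations, because $(H+y)A(y)-(H-y)A(-y)=2y(\zeta'+H\zeta)$.

\medskip\noindent {\it Proof of Theorem C.} Consider a solution with $q=0$. By
(\ref{kappa}) and (\ref{trinomial}) we have $A(t)=t^m(t+H)$, and we may take $y=H$.
Then (\ref{bethe}) gives $H=0$. So at $q=0$ our $m+1$ relations form a regular
sequence, and the quotient ring of Theorem C is a free $\QQ[q]$-module of rank
$$\frac{4\cdot 6\cdots(2m)\cdot(m+1)(m+2)}{(m+1)!}=(m+2)2^{m-1}.$$
By Propositions \ref{classical} and \ref{quantum} it maps onto $QH^*(X)$, which is
free of the same rank. \qed

\medskip\noindent {\it Remark.} For $m=2$, the variety $X$ is a hyperplane section of
$G(2,5)$. If we let $e_2=2c$, the presentation reduces to $H^4-3H^2c+c^2=0$ and
$c(H^2-2c)=q$. We recover the known equation $H^8-11qH^4-q^2=0$.

\medskip
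Now we turn to the spectrum, and we suppose that $m\ge 500$. The group $\CC^*$ rescales
the solutions according to the degrees. For a solution with $q\ne 0$, the number
$$\lambda=\frac{H^{m+2}}{q}=-\frac{4H^{m+2}}{(H+y)A(y)}$$
is invariant under rescaling. The eigenvalues of $H*$ at $q=1$ are the $(m+2)$-th
roots of these numbers, so we need to maximize $|\lambda|$. Note that $q\ne 0$ implies
$\zeta\neq 0$, hence $\kappa\ne 0$. We let $\rho=|\kappa|^{1/(2m+2)}$, and we choose the
sign of $y$ so that
\begin{equation}\label{sign}
|H+y|\ge|H-y|.
\end{equation}

\begin{prop}\label{far}
If $|y|\le 4\rho$, then $|\lambda|<\frac12(m/\pi)^{2m}$.
\end{prop}

\proof Each $x_i$ satisfies $|x_i|^{2m}|y^2-x_i^2|=\rho^{2m+2}$, hence $|x_i|\le 5\rho$.
So $|H|\le 5(m+1)\rho$ and $|A(-y)|\le(9\rho)^{m+1}$. By (\ref{kappa}) we get
$|A(y)|\ge(\rho/9)^{m+1}$. Since $|H+y|\ge|H|$, this yields
$$|\lambda|\le 4\big(45(m+1)\big)^{m+1}.$$
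For $m\ge 500$ we have $(m/\pi)^2\ge 1.12\cdot 45(m+1)$ and $1.12^m>360(m+1)$, which
implies the claim. \qed

\medskip
For the remaining solutions we rescale so that $y=1$, and we write $\kappa=w^{2m}$,
with $|w|<1/4$. The $\pm x_i$ are the roots of
\begin{equation}\label{roots}
x^{2m}(1-x^2)=w^{2m}.
\end{equation}
Let us describe these roots for $|w|\le 1/4$. For $|x|\le 1/3$ we have
$|(1-x^2)^{-1/2m}-1|\le 0.6|x|^2/m$. So the equation $x=w(1-x^2)^{-1/2m}$ has a unique
solution $x=\varphi(w)$ in this disc. The function $\varphi$ is holomorphic, odd and
injective, with
$$|\varphi(w)-w|\le|w|^3/m .$$
By Rouch\'e's theorem, (\ref{roots}) also has a unique root $b=b(w)$ in the disc
$|x-1|\le 1/4m$. It depends holomorphically on $w$, and
\begin{equation}\label{b}
1-b=\frac{w^{2m}}{b^{2m}(1+b)},\qquad\text{hence}\quad |1-b|\le 2\cdot 16^{-m}.
\end{equation}
For $w\ne 0$ the roots of (\ref{roots}) are therefore simple. They are $\pm b$ and the
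$\varphi(\omega w)$, for $\omega$ in the group $\mu_{2m}$ of $2m$-th roots of unity.

The $x_i$ contain one root from each opposite pair. So we may suppose that $x_0=\pm b$,
and that $x_1,\ldots,x_m$ are the $\varphi(\omega w)$, for $\omega$ in some set
$\Lambda\subset\mu_{2m}$ of representatives of $\mu_{2m}/\{\pm1\}$. If $x_0=b$, then
$|A(1)|\ge(2/3)^m$. Since $|A(1)A(-1)|=|w|^{2m}$, this would give $|A(1)|>|A(-1)|$,
which contradicts (\ref{bethe}) and (\ref{sign}). So $x_0=-b$.

For a given $\Lambda$, these formulas define $A(t)$ as a function of $w$, for
$|w|\le 1/4$. We have $|A(-1)|\ge(2/3)^m$, so the holomorphic function
$\varepsilon(w)=A(1)/A(-1)$ satisfies
\begin{equation}\label{epsilon}
|\varepsilon|=|w|^{2m}/|A(-1)|^2\le(3/8)^{2m}.
\end{equation}
The first equation in (\ref{bethe}) means that $H=(1+\varepsilon)/(1-\varepsilon)$, that is,
\begin{equation}\label{Phi}
\Phi_\Lambda(w):=\sum_{\omega\in\Lambda}\varphi(\omega w)-b-
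\frac{1+\varepsilon}{1-\varepsilon}=0 .
\end{equation}
Let $\Omega=\sum_{\omega\in\Lambda}\omega$. Our estimates show that on the whole disc,
\begin{equation}\label{linear}
|\Phi_\Lambda(w)-(\Omega w-2)|\le|w|^3+2^{-m}.
\end{equation}
In particular $\Phi_\Lambda(0)\ne 0$. So conversely, each zero of $\Phi_\Lambda$ defines
a solution with $q\ne 0$.

\begin{prop}\label{near}
For the solution defined by a zero of $\Phi_\Lambda$, we have $|\Omega|\ge 7$ and
$$\lambda=-\frac{4}{e^2}\Big(\frac{\Omega}{2}\Big)^{2m}e^{\theta},
\qquad\text{with}\quad |\theta|\le\frac{20m}{|\Omega|^3}.$$
\end{prop}

\proof By (\ref{linear}) we have $|\Omega w-2|\le 0.02$. So $|\Omega|\ge 7$ and
$1/m\le|w|\le 2.02/|\Omega|$. In particular $2^{-m}\le|w|^3/100$. Using (\ref{b}) we can
write
$$\lambda=-4\,w^{-2m}\cdot\prod_{j=1}^m(1+x_j)^{-1}\cdot
\frac{H^{m+2}\,b^{2m}(1+b)}{H+1}.$$
We estimate the three factors in turn. First, (\ref{linear}) gives
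$|\Omega w/2-1|\le 0.51|w|^3$. So $w^{-2m}=(\Omega/2)^{2m}e^{\theta_1}$, with
$|\theta_1|\le 1.1\,m|w|^3$.

Next, $\sum_{j\ge1}x_j=H+b$ and $\sum_{j\ge 1}x_j^2=1-b^2$. By (\ref{b}) and
(\ref{epsilon}), these sums differ from $2$ and $0$ by less than $2^{-m}$. Moreover
$|\log(1+x)-x+x^2/2|\le|x|^3/2$ for $|x|\le 1/3$. So the second factor is
$e^{-2+\theta_2}$, with $|\theta_2|\le 0.6\,m|w|^3$.

By (\ref{b}) and (\ref{epsilon}) again, the third factor is $e^{\theta_3}$, with
$|\theta_3|\le 2^{-m}$. Altogether $|\theta|\le 2m|w|^3\le 20m/|\Omega|^3$. \qed

\medskip
Let $s=\sin(\pi/2m)$. We say that $\Lambda$ is a {\it half-circle} if it consists of
$m$ consecutive elements of $\mu_{2m}$.

\begin{lemma}\label{gap}
If $\Lambda$ is a half-circle, then $\Omega^{2m}=(-1)^{m-1}s^{-2m}$. Otherwise
$|\Omega|\le s^{-1}-2s$.
\end{lemma}

\proof The first claim follows from the identity
$\sum_{j=0}^{m-1}e^{i\pi j/m}=e^{i\pi(m-1)/2m}/s$. For the second one, write
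$\Omega=|\Omega|u$ with $|u|=1$. Choose a half-circle $\Lambda_0$ on which
$\mathrm{Re}(\omega\bar u)\ge 0$. Then
$$|\Omega|=\sum_{\omega\in\Lambda}\mathrm{Re}(\omega\bar u)\le
s^{-1}-2\sum_{\omega\in\Lambda_0\setminus\Lambda}\mathrm{Re}(\omega\bar u).$$
At most one element of $\Lambda_0$ satisfies $\mathrm{Re}(\omega\bar u)<s$, and it has to
be an endpoint. Replacing an endpoint by its opposite produces another half-circle. So
if $\Lambda$ is not a half-circle, some term of the last sum is at least $s$. \qed

\medskip\noindent {\it Proof of Theorem A.} Fix a half-circle $\Lambda_0$. By
(\ref{linear}) and Rouch\'e's theorem, $\Phi_{\Lambda_0}$ has exactly one zero in the
disc $|w|\le 1/4$, and this zero is simple. Call $\lambda_0$ the invariant of the
corresponding solution. The other half-circles give the same solution, since $w$ is only
defined up to $\mu_{2m}$. By Proposition \ref{near} and Lemma \ref{gap},
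\begin{equation}\label{top}
\lambda_0=(-1)^m\frac{4}{e^2}(2s)^{-2m}e^{\theta},\qquad |\theta|\le 20ms^3<0.01 .
\end{equation}
In particular $|\lambda_0|\ge\frac12(m/\pi)^{2m}$, which exceeds $|\lambda|$ for all the
solutions of Proposition \ref{far}.

Any other solution is, up to rescaling, defined by a set $\Lambda$ which is not a
half-circle. The function $2\log x+20x^{-3}$ is increasing for $x\ge 7$. So Proposition
\ref{near} and Lemma \ref{gap} give
$$\frac1m\log\Big|\frac{\lambda}{\lambda_0}\Big|\le
2\log(1-2s^2)+\frac{20s^3}{(1-2s^2)^3}+20s^3\le-4s^2+41s^3<0 .$$
The maximum of $|\lambda|$ is thus attained on a unique $\CC^*$-orbit of solutions. Since
the relations have real coefficients, $\lambda_0$ must be real. By (\ref{top}), its sign
is $(-1)^m$.

Let us check that the scheme of solutions is reduced along this orbit. It is enough to
do so on the slice $\eta=1$. At our solution the roots of (\ref{trinomial}) are simple. So
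on this slice the equations $R_2=\cdots=R_m=0$ locally define a smooth curve, on which
$\kappa$, or equivalently $w$, is a coordinate. On this curve $\zeta'+H\zeta$ is the
product of $\Phi_{\Lambda_0}$ by a unit, so it has a simple zero. The last relation just
determines $q$.

The orbit therefore meets the fiber $q=1$ in $m+2$ reduced points. At these points the
values of $H$ are the $m+2$ solutions of $H^{m+2}=\lambda_0$. They are simple eigenvalues
of $H*$, and all the other eigenvalues have smaller modulus. Finally
$T=(m+2)|\lambda_0|^{1/(m+2)}$ is equivalent to $m^3/\pi^2$ by (\ref{top}). \qed

\medskip\noindent {\it Remark.} For homogeneous and horospherical varieties, the proofs of
Conjecture $\cO$ in \cite{cl,lms,bfss} apply the Perron-Frobenius theorem to a quantum
Chevalley formula. For odd $m\ge 500$, Theorem A shows that there is no basis of
$H^*(X_m)$ in which the matrix of $H*$ has non-negative entries.

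\section{The quantum period}

We will show that the quantum period of $X$ does not detect the large eigenvalues found in
the previous section. We start with two general facts, the first of which is standard.

\begin{lemma}\label{growth}
Let $M$ be a prime Fano manifold. Then $G_M$ is an entire function of exponential type at
most $T(M)$. Moreover, suppose that $|z|=1$, and that $\mathrm{Re}(zu)<T'$ for each
eigenvalue $u$ of $c_1(M)*$. Then $G_M(z\tau)=O(e^{T'\tau})$ as $\tau\to+\infty$.
\end{lemma}

\proof Let $D$ be the degree operator on cohomology. By the quantum differential equation,
$J_M(\tau)$ is the image of the unit class by an operator $S(\tau)$ such that
$$\frac{dS}{d\tau}=S\circ\big(c_1(M)*_{q=1}-D/\tau\big).$$
Both claims follow from Gr\"onwall's inequality along rays, in a basis where the matrix of
$c_1(M)*$ is close enough to being diagonal. \qed

\medskip
The second fact expresses $G_d(M)$ as the multiplicity of a cone. For flag manifolds this
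interpretation is due to Braverman \cite{braverman}. The argument uses Givental's graph
space \cite{givental}, and only requires the curves through one point to be free.

Suppose that $M$ is embedded in $\PP(E)$ with hyperplane class $H$, and fix a point
$x=[v]\in M$. Consider the affine space $\mathbb A_d$ of polynomials
$$t^dv+t^{d-1}v_1+\cdots+v_d,\qquad v_i\in E,$$
where the coordinates of $v_i$ are given weight $i$. The morphisms $f:\PP^1\to M$ of degree
$d$ with $f(\infty)=x$ form a locally closed subset $\cZ_d^\circ(M)$ of $\mathbb A_d$. Let
$\cZ_d(M)$ be its closure, and $h_d(M,z)$ the Hilbert series of the graded ring
$\CC[\cZ_d(M)]$.

\begin{lemma}\label{multiplicity}
Suppose that $r\ge 2$, and that $f^*TM$ is globally generated whenever $f(\infty)=x$. Then
$$G_d(M)=\lim_{z\to1^-}(1-z)^{rd}\,h_d(M,z).$$
\end{lemma}

\proof In the graph space $\overline{M}_{0,0}(M\times\PP^1,(d,1))$, consider the open subset
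of stable maps with no vertical component over $\infty$. Let $\Gamma_x$ be the fiber over $x$
of the evaluation at $\infty$. It has a virtual class of dimension $rd$, which is equivariant
for the action of $\CC^*$ on $\PP^1$.

The only fixed locus in $\Gamma_x$ is the fiber over $x$ of $\overline{M}_{0,1}(M,d)$, the
stable map being attached over $0$ to the constant section. Its virtual normal bundle has Euler
class $\hbar(\hbar-\psi)$, where $\hbar$ is the equivariant parameter. By virtual localization
\cite{gp}, the equivariant integral of $1$ over $[\Gamma_x]^{vir}$ is $G_d(M)\hbar^{-rd}$.

Givental's morphism restricts to a proper equivariant map $\Gamma_x\to\mathbb A_d$. It sends
the graph of $f$, with vertical trees of degrees $d_i$ attached over the points $t_i$, to
$\prod_i(t-t_i)^{d_i}f(t)$. By our hypothesis, each $\cZ^\circ_{d'}(M)$ is unobstructed of
dimension $rd'$. So the image of the locus where $f$ has degree $d'<d$ has dimension at most
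$rd'+d-d'<rd$. Over $\cZ_d^\circ(M)$ the map is an isomorphism, and the virtual class is the
fundamental class. The push-forward of $[\Gamma_x]^{vir}$ is therefore $[\cZ_d(M)]$.

We conclude that $G_d(M)\hbar^{-rd}$ is the equivariant multiplicity of the cone $\cZ_d(M)$ at
its vertex. This multiplicity is given by the leading term of the Hilbert series at $z=1$ (see
\cite[section 6.6]{cg}). \qed

\medskip
By Lemma \ref{free}, this applies to any point of $X^\circ$. It also applies to the spinor
variety $W=OG(m+2,2m+4)_+$, which is homogeneous of index $2m+2$.

\begin{prop}\label{comparison}
For any $a\ge 0$, we have $\;0\le G_{2a}(X)\le G_a(W)/(a!)^2$.
\end{prop}

\proof Consider the quadratic space $V\oplus\fsl_2$, of dimension $2m+4$. It acts on the sum of
two copies of $Hom(\CC^2,\Delta)$, exchanging them. The vector $(v,\xi)$ sends an element
$\beta$ of the first copy to $v.\beta-\beta\circ\xi$, and an element $\beta$ of the second copy
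to $v.\beta+\beta\circ\xi$. The square of this operator is $Q(v)+\det\xi$. We get a graded
Clifford module of dimension $2^{m+2}$, so the two copies are the half-spin representations. We
embed $W$ by the first one.

Let $[P]\in X$, and compose $\sigma$ with an isomorphism $\CC^2\simeq P$. The annihilator of the
resulting spinor $\beta$ is $\cI_P$. By Proposition \ref{bundle} it is maximal isotropic, so
$\beta$ is pure and defines a point of $W$.

As base points we choose $[\cS_U]\in Y\subset X$ and $[\beta_0]\in W$, where
$\beta_0:\CC^2\simeq\cS_U$ is an isomorphism. Let $B$ be the space of polynomials
$$\gamma(t)=t^{a-1}\gamma_1+\cdots+\gamma_a,\qquad\gamma_i\in Hom(\CC^2,\CC),$$
where $\gamma_i$ has weight $i$. A pair $(\beta(t),\gamma(t))\in\cZ_a(W)\times B$ is a polynomial
family of linear maps from $\CC^2$ to $\Delta\oplus\CC$. Taking its second exterior power defines
a graded morphism
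$$\cZ_a(W)\times B\lra\mathbb A_{2a},$$
where $\mathbb A_{2a}$ is the affine space that contains $\cZ_{2a}(X)$.

Suppose that $f\in\cZ^\circ_{2a}(X)$ satisfies $f^*\cP\simeq\cO(-a)^{\oplus 2}$. Choose such an
isomorphism that agrees with $\beta_0$ at infinity. The inclusion of $f^*\cP$ in the trivial bundle
is then given by a pair $(\beta(t),\gamma(t))$ with leading term $t^a(\beta_0,0)$. Each $\beta(t)$
is a nonzero pure spinor, so $f$ belongs to the image of our morphism. By Lemma \ref{free}, such
maps $f$ are dense in $\cZ_{2a}(X)$.

It follows that $\CC[\cZ_{2a}(X)]$ is a quotient of a graded subring of $\CC[\cZ_a(W)\times B]$.
Hence, for $0<z<1$,
$$0\le h_{2a}(X,z)\le h_a(W,z)\prod_{i=1}^a(1-z^i)^{-2}.$$
Since $2a(m+2)=a(2m+2)+2a$, the claim follows from Lemma \ref{multiplicity}. \qed

\medskip\noindent {\it Proof of Theorem B.} Recall that $r=m+2$. We consider the even part of the
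quantum period,
$$G_{ev}(\tau)=\sum_{a\ge0}G_{2a}(X)\tau^{2ra}=\frac12\big(G_X(\tau)+G_X(e^{i\pi/r}\tau)\big).$$
Let $k=2m+2$. By Lemma \ref{growth} and Cauchy's inequalities, there is a constant $C$ such that
$G_a(W)\le C(T(W)+1)^{ka}/(ka)!$ for all $a$. Since $2r=k+2$, Proposition \ref{comparison} gives,
for $\tau>0$,
\begin{equation}\label{upper}
0\le G_{ev}(\tau)\le C\sum_{a\ge0}\frac{\big((T(W)+1)\tau\big)^{ka}}{(ka)!}
\Big(\frac{\tau^a}{a!}\Big)^2\le Ce^{(T(W)+3)\tau}.
\end{equation}

By the quantum Chevalley formula for $W$ \cite{kt}, the product of the hyperplane class with a
Schubert class is, at $q=1$, a sum of at most $m+2$ Schubert classes with coefficients one. So
$T(W)\le(2m+2)(m+2)$. On the other hand, (\ref{top}) implies that for $m\ge 500$,
$$|\lambda_0|^{1/(m+2)}\ge(m/\pi)^{3/2}>2m+3 .$$
Therefore $T=T(X)>T(W)+3$.

Since $m$ is even, $X$ satisfies Conjecture $\cO$ and (\ref{asymptotic}) applies. Let $\alpha_0$ be
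the degree zero component of $\alpha_X$. By Theorem A, each eigenvalue $u$ of $c_1(X)*$ satisfies
$\mathrm{Re}(e^{i\pi/r}u)<T$. By Lemma \ref{growth}, $G_X(e^{i\pi/r}\tau)=O(e^{T'\tau})$ for some
$T'<T$. We deduce that
$$\lim_{\tau\to+\infty}\tau^{n/2}e^{-T\tau}G_{ev}(\tau)=\alpha_0/2 .$$
But this limit is zero by (\ref{upper}), so $\alpha_0=0$. The degree zero component of
$\widehat\Gamma_X$ is $1$, so the nonzero class $\alpha_X$ is not proportional to it. \qed

\begin{thebibliography}{99}

\bibitem{bfss} L. Bones, G. Fowler, L. Schneider, R. Shifler, {\it Conjecture $\cO$ holds for some
horospherical varieties of Picard rank 1}, Involve 13 (2020).

\bibitem{braverman} A. Braverman, {\it Instanton counting via affine Lie algebras I: equivariant
$J$-functions of (affine) flag manifolds and Whittaker vectors}, CRM Proc. Lecture Notes 38, AMS, 2004.

\bibitem{cl} D. Cheong, C. Li, {\it On the Conjecture $\cO$ of GGI for $G/P$}, Adv. Math. 306 (2017).

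\bibitem{chow} C. H. Chow, {\it Gamma conjecture I for flag varieties}, preprint (2025).

\bibitem{cg} N. Chriss, V. Ginzburg, {\it Representation theory and complex geometry},
Birkh\"auser, 1997.

\bibitem{ggi} S. Galkin, V. Golyshev, H. Iritani, {\it Gamma classes and quantum cohomology of Fano
manifolds: Gamma conjectures}, Duke Math. J. 165 (2016).

\bibitem{ghikls} S. Galkin, J. Hu, H. Iritani, H. Ke, C. Li, Z. Su, {\it Revisiting Gamma
conjecture I: counterexamples and modifications}, arXiv:2405.16979.

\bibitem{gi} S. Galkin, H. Iritani, {\it Gamma conjecture via mirror symmetry}, Adv. Stud. Pure
Math. 83 (2019).

\bibitem{givental} A. Givental, {\it Equivariant Gromov-Witten invariants}, Int. Math. Res. Not.
(1996).

\bibitem{gz} V. Golyshev, D. Zagier, {\it Proof of the gamma conjecture for Fano 3-folds of Picard
rank 1}, Izv. Math. 80 (2016).

\bibitem{gpps} R. Gonzales, C. Pech, N. Perrin, A. Samokhin, {\it Geometry of horospherical
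varieties of Picard rank one}, Int. Math. Res. Not. (2022).

\bibitem{gp} T. Graber, R. Pandharipande, {\it Localization of virtual classes}, Invent. Math. 135
(1999).

\bibitem{kanemitsu} A. Kanemitsu, {\it Fano manifolds and stability of tangent bundles}, J. Reine
Angew. Math. 774 (2021).

\bibitem{ke} H.-Z. Ke, {\it On Conjecture $\cO$ for projective complete intersections}, Int. Math.
Res. Not. (2024).

\bibitem{kt} A. Kresch, H. Tamvakis, {\it Quantum cohomology of orthogonal Grassmannians},
Compos. Math. 140 (2004).

\bibitem{lms} C. Li, L. Mihalcea, R. Shifler, {\it Conjecture $\cO$ holds for the odd symplectic
Grassmannian}, Bull. Lond. Math. Soc. 51 (2019).

\bibitem{pasquier} B. Pasquier, {\it On some smooth projective two-orbit varieties with Picard
number 1}, Math. Ann. 344 (2009).

\bibitem{ss} F. Sanda, Y. Shamoto, {\it An analogue of Dubrovin's conjecture}, Ann. Inst. Fourier 70
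(2020).

\bibitem{st} B. Siebert, G. Tian, {\it On quantum cohomology rings of Fano manifolds and a formula
of Vafa and Intriligator}, Asian J. Math. 1 (1997).

\end{thebibliography}

\end{document}
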